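\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\allowdisplaybreaks

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\oC}{\mathbb{C}}
\newcommand{\oZ}{\mathbb{Z}}
\newcommand{\oQ}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\catU}{\mathscr{U}}
\newcommand{\catC}{\mathscr{C}}
\newcommand{\catZ}{\mathscr{Z}}
\newcommand{\YD}{\mathscr{YD}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\dd}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\WW}[1]{\mathscr{W}^{(2)}_{#1}}
\newcommand{\SL}[1]{s\ell(#1)}
\newcommand{\hSL}[1]{\widehat{s\ell}(#1)}
\newcommand{\SSL}[2]{s\ell(#1|#2)}
\newcommand{\qSSL}[2]{U_q s\ell(#1|#2)}
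\newcommand{\bref}[1]{\textbf{\ref{#1}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sh}{Sh}

\numberwithin{equation}{section}
\makeatletter
\def\@secnumfont{\bfseries}
\def\subsubsection{\@startsection{subsubsection}{3}%
  \z@{.5\linespacing\@plus.7\linespacing}{-.5em}{\normalfont\bfseries}}
\makeatother

\swapnumbers
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}

\begin{document}

\title{$\WW{n}$ modules and the $\SSL{n}{1}$ quantum supergroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine the category of weight modules of the simple
  Feigin--Semikhatov algebra $\WW{n}(k)$ for every $n\geq2$ and every
  nondegenerate admissible level.  It is a rigid braided tensor
  category.  It is equivalent to the representation category of the
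  $\SSL{n}{1}$ quantum supergroup, with the even part replaced by the
  $W_n$ minimal model and a pair of free bosons.  This gives the
  fusion rules of standard modules and identifies the algebra with the
  kernel of a screening.  The proof is based on filtering modules by
  the order of vanishing of the abelian current~$\cE(z)$.
\end{abstract}

\maketitle

\section{Introduction}
At a fractional admissible level, $\hSL2$ is the basic example of a
chiral algebra with a continuum of simple modules and a nonsemisimple
representation category.  Feigin and Semikhatov~\cite{FS} included it,
as the case $n=2$, in a series of algebras $\WW{n}(k)$.  These have two
currents $\cE$ and $\cF$ of dimension $\frac n2$ and a current $\cH$
such that
\begin{equation*}
  \cH(z)\cH(w)=\frac{\ell}{(z-w)^2},\quad
  \cH(z)\cE(w)=\frac{\cE}{z-w},\quad
  \cH(z)\cF(w)=-\frac{\cF}{z-w},
\end{equation*}
where $\ell=\frac{n-1}{n}\kappa-1$ and $\kappa=k+n$.  The algebras were
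found as centralizers of screenings representing $\qSSL{n}{1}$ with
$q=e^{i\pi\kappa}$.  The guiding expectation was that a vertex algebra
and the quantum group of its screenings determine each other.

The relations among vertex algebras proposed in~\cite{FS} are now
theorems.  The $\WW{n}$ algebra is the subregular W~algebra of
$\SL{n}$~\cite{Gen}, and its dualities with superalgebras are proved
in~\cite{CGN,CL}.  The duality with the quantum group is a statement of
a different kind.  In its strong form, the logarithmic
Kazhdan--Lusztig correspondence~\cite{FGST,ST}, it asks for an
equivalence of braided tensor categories.  We prove this equivalence
for all $n\geq2$ and all nondegenerate admissible levels,
\begin{equation}\label{level}
  \kappa=\frac{p}{p'},\qquad p,p'\geq n,\qquad\gcd(p,p')=1.
\end{equation}
Throughout, $k$ is as in~\eqref{level} and $V$ denotes the simple
quotient of~$\WW{n}(k)$.

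\subsubsection*{$\WW{n}$ modules from free fields}
We give $V$ the energy-momentum tensor $L=\cT+(\frac n2-1)\dd\cH$,
where $\cT$ is the one in~\cite{FS}.  Then $\cE$ and $\cF$ have the
integer dimensions $1$ and $n-1$.  Eigenvalues of $\cH_0$ are called
\textit{charges}.  A \textit{weight module} is a $V$-module that is a
direct sum of $\cH_0$-eigenspaces, each of which is a direct sum of
finite-dimensional generalized $L_0$-eigenspaces with the real parts of
the eigenvalues bounded below.  The bound may depend on the charge.
Let $\catU$ be the category of finitely generated weight modules.

Let $W$ be the simple principal W~algebra of $\SL{n}$ at level $k$.  It
is rational and $C_2$-cofinite~\cite{Ar1,Ar2}.  Its simple modules
$E(\lambda,\lambda')$ are labeled by dominant weights of levels $p-n$
and $p'-n$, modulo the simultaneous action of $\oZ_n$~\cite{FKW}.  Let
$\Pi$ be the algebra generated by $\cH$ and $e^{\pm\Xi}$, where $\Xi$
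is a lightlike scalar and $e^{\Xi}$ has charge~$1$.  Its simple weight
modules are $\Pi_\nu(\mu)$, where $\nu\in\oZ$ is the zero mode of
$\dd\Xi$ and $\mu\in\oC/\oZ$ is the class of the charges.  The
realization in~\cite{FS} gives an embedding~\cite{Feh}
\begin{equation*}
  V\subset A=W\otimes\Pi,\qquad\cE=e^{\Xi}.
\end{equation*}
We call $E(\lambda,\lambda')\otimes\Pi_\nu(\mu)$ a \textit{standard
  module} of \textit{order} $\nu$ and charge~$\mu$.

\begin{Thm}\label{thm:rigid}
  Every module in $\catU$ has finite length.  Every standard module
  lies in $\catU$ and has a unique simple submodule, and this gives a
  bijection between standard and simple modules.  With the
  Huang--Lepowsky--Zhang fusion product $\boxtimes$, the category
  $\catU$ is a rigid braided tensor category with enough projectives.
\end{Thm}

\subsubsection*{$\WW{n}$ modules from $\qSSL{n}{1}$}
Finite direct sums of standard modules, with $A$-linear maps, form a
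semisimple rigid braided category $\catC$.  We write $\odot$ for its
tensor product and $c$ for its braiding.  It is the product of the
modular category of $W$~\cite{Hu1} and a category of invertible
objects, with
$\Pi_\nu(\mu)\odot\Pi_{\nu'}(\mu')=\Pi_{\nu+\nu'}(\mu+\mu')$.  We set
\begin{equation*}
  X_j=E(0,\omega_j)\otimes\Pi_j(0),\qquad 0\leq j\leq n,
\end{equation*}
where $\omega_j$ are the fundamental weights and
$\omega_0=\omega_n=0$.  For $p'>n$, the fermionic screening current
of~\cite{FS} generates $X=X_1$ and defines a map $\Psi:A\to X$.  For
$p'=n$, the weights $\omega_1,\dots,\omega_{n-1}$ are outside the Kac
table.  We then set $X_1=\dots=X_{n-1}=0$ and $X=X_n$.

\begin{Thm}\label{thm:KL}
  The Nichols algebra of $X$ in $\catC$ is the quantum exterior algebra
  $\fB=X_0\oplus X_1\oplus\dots\oplus X_n$.  There is an equivalence of
  braided tensor categories
  \begin{equation*}
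    \catU\simeq\YD(\fB)
  \end{equation*}
  with the category of Yetter--Drinfeld $\fB$-modules in $\catC$.  It
  takes a standard module $S$ to the coinduced \textup{(}dual
  Kac\textup{)} module $\fB\odot S$.
\end{Thm}

An object of $\YD(\fB)$ is an object of $\catC$ with actions of the
exterior algebras of $X$ and $X^*$.  The braided commutator of the two
actions is expressed through $1-c^2$, see~\eqref{YD}.  The same
construction, applied to the vector representation of $U_qg\ell(n)$
placed in odd degree, adds the $2n$ odd generators and gives
$\qSSL{n}{1}$ (cf.~\cite{Maj2}).  It is in this sense that $\YD(\fB)$
is the representation category of the quantum supergroup.  Its even
part is truncated to the labels $\lambda'$ of level $p'-n$.  The labels
$\lambda$ belong to the second quantum group in~\cite{FS}, the quantum
$\SL{n}$ with the parameter $e^{i\pi/\kappa}$.

\begin{Cor}\label{cor}
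  \textup{(i)} For standard modules $S$ and $S'$, the product
  $S\boxtimes S'$ has a filtration with the quotients
  $X_j\odot S\odot S'$, $0\leq j\leq n$.  It is their direct sum if the
  total charge is not rational.

  \textup{(ii)} For $p'>n$, the algebra $V$ is the entire kernel of
  $\Psi:A\to X$.
\end{Cor}

For $n=2$, the two theorems are the outcome of a series of papers.  The
abelian category was described in~\cite{ACK}, the tensor structure was
constructed in~\cite{Cr2}, and rigidity was proved
in~\cite{CMY3,NORW}.  The equivalence with quantum $\SSL21$ is a recent
theorem of Creutzig and Lentner~\cite{CrLe}, which is the closest
earlier result.  The level $\kappa=\frac{n}{n+1}$, where $W$ is
trivial, is covered by the results on singlet
algebras~\cite{CMY2,CLR}.  For $n\geq3$ and a general
level~\eqref{level}, to our knowledge, neither the tensor structure nor
rigidity was known, even for the Bershadsky--Polyakov algebra.
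Standard modules were studied in~\cite{Ad,AKR,Feh}.  Fusion rules of
the form~\bref{cor}(i) were predicted from the Verlinde formula for
$n=2$ in~\cite{CR} and for $n=3$ in~\cite{FR}.

We follow the scheme of~\cite{CLR,CrLe}: describe the nonlocal
$A$-modules in $\catU$ and map $\catU$ to their relative center.  Two
arguments let us do this without first knowing any fusion product or
projective cover.  The first uses the fact that $A$ is obtained from
$V$ by inverting $\cE(z)$.  Filtering modules by the order of vanishing
of this current classifies the simple modules and produces a Hopf
algebra in~$\catC$.  (The underlying picture, with zeros of $\cE(z)$ as
insertions of a degenerate field, is familiar from~\cite{RT}.)  The
second argument shows that a tensor functor that is an equivalence at
generic charges is an equivalence at all charges.  Rigidity then comes
as a consequence.

Section~\ref{sec:current} contains the vertex-algebra part.  The
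realization is recalled in~\bref{sec:realization}, the filtration is
introduced in~\bref{sec:order}, simple modules are classified
in~\bref{sec:simple}, and the fusion product is constructed
in~\bref{sec:fusion}.  In Sec.~\ref{sec:qg}, we construct the Hopf
algebra in~\bref{sec:nonlocal}, prove the equivalence
in~\bref{sec:generic}--\bref{sec:all}, and identify the Hopf algebra
in~\bref{sec:exterior}.  Examples are in the Appendix.

\section{$\WW{n}$ modules from the current $\cE$}\label{sec:current}

\subsection{The realization}\label{sec:realization}
We label the modes of a field in two ways,
\begin{equation*}
  a(z)=\sum_ja_{(j)}z^{-j-1}=\sum_ja_{[j]}z^{j}.
\end{equation*}

\subsubsection{Generators}
The universal subregular W~algebra is strongly generated by $\cE$,
$\cF$, $\cH$, and neutral fields of dimensions $2,\dots,n-1$.  We use
its maximally asymmetric realization~\cite{FS,Gen,Feh}.  Let $\varphi$
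be a scalar field with values in the Cartan subalgebra of $\SL{n}$, and
let $h_1,\dots,h_n$ be the weights of the vector representation.  We
set
\begin{equation*}
  b=\cH-\ell\,\dd\Xi,\qquad R_{i-1}=b-\sqrt\kappa\,(h_i,\dd\varphi).
\end{equation*}
Then $\cE=e^\Xi$ and, with normal ordering understood,
\begin{equation}\label{F}
  \begin{split}
    \cF&=-\Bigl(\bigl((\kappa-1)\dd+R_{n-1}\bigr)\cdots
    \bigl((\kappa-1)\dd+R_0\bigr)1\Bigr)e^{-\Xi}\\
    &=-\sum_{j=0}^n w_j\otimes
    \Bigl(\bigl((\kappa-1)\dd+b\bigr)^{n-j}1\Bigr)e^{-\Xi}.
  \end{split}
\end{equation}
Here $w_0=1$, $w_1=0$, and $w_2,\dots,w_n$ are the Miura generators of
the universal principal W~algebra $W^k$.  This realization is a
conformal embedding in $W^k\otimes\Pi$.  Its image is annihilated by
the screening $\oint e^{\psi}$, where $\dd\psi=R_0$.

\subsubsection{Gradings}\label{sec:gradings}
The highest weight of $E(\lambda,\lambda')$ is that of the exponential
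with the momentum $\lambda/\sqrt\kappa-\sqrt\kappa\lambda'$.  Its
dimension is
\begin{equation}\label{Delta}
  \Delta(\lambda,\lambda')=
  \frac{|\lambda+\rho-\kappa(\lambda'+\rho)|^2-(1-\kappa)^2|\rho|^2}
  {2\kappa}.
\end{equation}
An exponential in $\Pi_\nu(\mu)$ with charge $\mu$ has the momentum
squared $2\nu\mu-\ell\nu^2$ and the dimension
$(\nu+1)\mu-\frac12\ell\nu(\nu+n)$.  On a standard module of order
$\nu$, the operator $d_\nu=L_0-(\nu+1)\cH_0$ therefore has its spectrum
in
\begin{equation}\label{spectrum}
  \Delta(\lambda,\lambda')-\tfrac12\ell\nu(\nu+n)+\oZ_{\geq0}
  \subset\oQ,
\end{equation}
with finite multiplicities at each charge.  The modes $\cE_{[j]}$,
$(e^{-\Xi})_{[j]}$, and $\cF_{(j)}$ change $d_\nu$ by $j-\nu$, $j+\nu$,
and $n+\nu-1-j$ respectively.

In particular, $d_0$ is a nonnegative grading of $A$ in which every
$e^{t\Xi}$ has degree zero.  It follows that for a fixed $a\in A$,
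there is an $r$ such that
\begin{equation}\label{uniform}
  (z-w)^r[e^{t\Xi}(z),a(w)]=0,\qquad
  [e^{t_1\Xi}(z_1),\dots[e^{t_r\Xi}(z_r),a(w)]\dots]=0
\end{equation}
for all $t$ and $t_i$.  Hence, on any $V$-module, the modes of $\cE$
commute, and their adjoint action on the modes of $V$ is locally
nilpotent.  The same holds for $\cF$, because $L_0+(n-1)\cH_0$ is a
nonnegative grading of $V$ in which $\cF$ has degree zero.

\subsubsection{Powers of $\cE(z)$}\label{sec:powers}
Suppose that on some module, $\cE_{[j]}$ is locally nilpotent for
$j<\nu$ and $e=\cE_{[\nu]}$ is bijective.  We write
$\cE(z)=z^\nu e\,(1+x(z))$.  Modulo the annihilator of a given vector
in $\oC[\cE_{[j]},e^{-1}]$, the series $x(z)$ is a Laurent series with
no constant term and with a nilpotent polar part.  Hence
\begin{equation}\label{power}
  \cE(z)^t=z^{t\nu}e^t\sum_{r\geq0}\binom tr x(z)^r
\end{equation}
is a field for every $t\in\oZ$.  On a given vector, each coefficient of
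the sum is a polynomial in~$t$.

Conversely, let $\bar\cE(z)$ be a field whose modes commute with each
other and with those of $\cE$, and let $\cE(z)\bar\cE(z)=1$.  Suppose
that $\cE_{[j]}$ for $j<\nu$ and $\bar\cE_{[j]}$ for $j<-\nu$ are
locally nilpotent.  Then $\cE_{[\nu]}\bar\cE_{[-\nu]}-1$ is locally
nilpotent.  Therefore $\cE_{[\nu]}$ is bijective, and $\bar\cE(z)$ is
given by~\eqref{power} with $t=-1$.  This applies to $e^{-\Xi}(z)$ on a
standard module of order $\nu$, and on $W^k\otimes\Pi$ with $\nu=0$.

\begin{lemma}\label{lem:basic}
  \textup{(a)} For $N\geq1$, we have $\cF_{(j)}e^{N\Xi}=0$ if
  $j\geq n$, and $\cF_{(n-1)}e^{N\Xi}=c_Ne^{(N-1)\Xi}$ with
  $c_N\neq0$.

  \textup{(b)} The realization induces an embedding $V\subset A$.  The
  algebra $A$ is generated by $V$ and $e^{-\Xi}$, and $\cE_{[0]}$ is
  locally nilpotent on $A/V$.

  \textup{(c)} The module $V$ is a quotient of
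  $D=W\otimes\Pi_{-n}(0)$.

  \textup{(d)} In $V/C_2(V)$, every neutral homogeneous element of
  positive dimension is nilpotent modulo~$\cH$.
\end{lemma}
\begin{proof}
  (a) The highest pole of $\cF(z)e^{N\Xi}$ is found by replacing each
  $R_i(z)$ in~\eqref{F} with $N/z$.  This gives
  $c_N=-\prod_{i=0}^{n-1}(N-i(\kappa-1))$, which is nonzero because
  $p'\geq n$.

  (b) The universal algebra and $e^{-\Xi}$ generate a subalgebra of
  $W^k\otimes\Pi$ that contains $\Pi$.  It therefore has the form
  $W'\otimes\Pi$.  By~\eqref{F}, $W'$ contains all the $w_j$, and so
  $W'=W^k$.  Now let $I$ be an ideal of the universal algebra.  The
  vectors sent into $I$ by a power of $\cE_{[0]}$ form an ideal
  $I_\loc$ of $W^k\otimes\Pi$, by~\eqref{uniform} and~\eqref{power}.
  If $I$ is the whole algebra, then $I_\loc=W^k\otimes\Pi$.  If $I$ is
  the maximal ideal, then it contains no $e^{N\Xi}$ by~(a).  In that
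  case $I_\loc$ is proper and vanishes in~$A$.

  (c) We take contragredient modules with respect to $\cT$, reading
  $(-1)^{\Delta}$ as $e^{i\pi\Delta}$.  The algebra $V$ is self-dual
  because it is simple and its dimension-$1$ fields are
  primary~\cite{Li1}.  Hence the dual of $A$ maps onto $V$.  This dual
  is $W\otimes\Pi_\nu(0)$ for some $\nu$.  On it, $\cE_{[-n]}$ is
  proportional to the transpose of $\cE_{[0]}$ and is thus bijective.
  Therefore $\nu=-n$.

  (d) By~\cite{Ar1}, the associated variety of $V$ lies in the
  intersection of the subregular Slodowy slice with the nilpotent
  cone.  This is the surface $\cE\cF=\mathrm{const}\cdot\cH^n$, on
  which the neutral functions are polynomials in~$\cH$.
\end{proof}

\subsection{The order of vanishing of $\cE(z)$}\label{sec:order}
For a $V$-module $M$, we set
\begin{equation*}
  M^{\geq\nu}=\{m\in M\mid
  \cE_{[j]}\text{ acts nilpotently on $m$ for each $j<\nu$}\}.
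\end{equation*}
By~\bref{sec:gradings}, these are submodules.  They decrease with
$\nu$, and their union is~$M$.  We call $M$ \textit{pure of order
  $\nu$} if $M=M^{\geq\nu}$ and $\cE_{[\nu]}$ is injective.  The
quotient $M^{\geq\nu}/M^{\geq\nu+1}$ is pure of order $\nu$, and so is
a standard module of order~$\nu$.

\begin{lemma}\label{lem:bound}
  If $m\neq0$ and $\cF_{(j)}m=0$ for all $j\geq B$, then
  $m\notin M^{\geq B+1}$.
\end{lemma}
\begin{proof}
  The operator $P(z)=\operatorname{Res}_x x^B(x-z)^{n-1}\cF(x)$ is a
  polynomial in $z$ and annihilates $m$.  The commutator formula
  and~\bref{lem:basic}(a) give
  \begin{equation*}
    P(z)\,\cE(z)^Nm=c_Nz^B\cE(z)^{N-1}m.
  \end{equation*}
  By induction, $\cE(z)^Nm$ contains a power $z^s$ with $s\leq BN$.
  But $m\in M^{\geq B+1}$ would imply $\cE(z)^Nm=O(z^{(B+1)N-C})$ with
  $C$ independent of~$N$.
\end{proof}

\begin{lemma}\label{lem:add}
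  An intertwining operator $\cY$ of type $\binom{M_3}{M_1\,M_2}$ maps
  $M_1^{\geq\nu_1}\otimes M_2^{\geq\nu_2}$ to series with coefficients
  in $M_3^{\geq\nu_1+\nu_2}$.
\end{lemma}
\begin{proof}
  Let $j<\nu_1+\nu_2$ and $m_i\in M_i^{\geq\nu_i}$.  We expand
  $\operatorname{Res}_x x^{\nu_1-j-1}(x-z)^{-\nu_1}\cE(x)$ in
  nonnegative powers of $z$ and write it as $\cE_{[j]}+zT(z)$.  By the
  Jacobi identity, its action on $f(z)=\cY(m_1,z)m_2$ is a finite sum
  of terms in which either some $\cE_{[i]}$ with $i<\nu_1$ is applied
  to $m_1$, or some $\cE_{[i]}$ with $i<\nu_2$ is applied to $m_2$.
  Hence $(\cE_{[j]}+zT(z))^Nf(z)=0$ for some~$N$.  All these operators
  commute, and so $\cE_{[j]}^{N+s}f(z)$ equals $z^{s+1}$ times a power
  series of operators applied to $f(z)$.  The powers of $z$ in $f(z)$
  are bounded below in each coset of $\oZ$.  Each coefficient of $f$ is
  therefore annihilated by a power of~$\cE_{[j]}$.
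\end{proof}

The next proof continues identities polynomially in an exponent, as in
Mathieu's twisted localization~\cite{Mat}.

\begin{lemma}\label{lem:loc}
  Let $M$ be a weight module that is pure of order $\nu$, and let
  $e=\cE_{[\nu]}$.  The action of $V$ on $M$ extends to an action of $A$
  on $M_\loc=\oC[e^{\pm1}]\otimes_{\oC[e]}M$.  This $A$-module is a
  direct sum of standard modules of order~$\nu$.
\end{lemma}
\begin{proof}
  Because $\operatorname{ad}e$ is locally nilpotent, the powers of $e$
  form an Ore set.  A mode $a$ of $V$ acts on $M_\loc$ by
  \begin{equation*}
    a\,e^tm=\sum_{r\geq0}\binom tr e^{t-r}
    (-\operatorname{ad}e)^r(a)\,m,\qquad t\in\oZ.
  \end{equation*}
  The fields so defined are truncated on $e^tm$ uniformly in $t$.
  Each Borcherds identity, applied to $e^tm$ and multiplied by
  $e^{-t}$, is polynomial in $t$ and holds for $t\geq0$.  Hence
  $M_\loc$ is a $V$-module.

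  On $M_\loc$, we have the fields~\eqref{power}.  For $a\in V$, they
  satisfy~\eqref{uniform} when the exponents are nonnegative.  After
  the factors $z^{t\nu}e^t$ are removed on the left, these identities
  are polynomial in the exponents.  They therefore hold for all
  integer exponents.  Thus $\bar\cE(z)=\cE(z)^{-1}$ is local with
  respect to $V$, and together they generate a vertex algebra $A'$ of
  fields on~$M_\loc$.

  By the second identity in~\eqref{uniform}, each generator of $A'$ is
  annihilated by all sufficiently long products of the modes
  $\cE_{(j)}$ and $\bar\cE_{(j)}$ with $j\geq0$.  By the commutator
  formula, the same is true of every element of $A'$.  We can
  therefore apply~\bref{sec:powers} to $A'$ with $\nu=0$.  It shows
  that $\cE_{[0]}$ is bijective on $A'$.  By~\bref{lem:basic}(b), the
  map $V\to A'$ then extends to a $V$-linear map $A\to A'$.  This map
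  intertwines $e^{-\Xi}(z)$ with the field of $\bar\cE$, because both
  are given by~\eqref{power}.  It preserves the vacuum and intertwines
  generating fields, and so it is a homomorphism of vertex algebras.
  Thus $M_\loc$ is an $A$-module.

  The zero mode of $\dd\Xi(z)=\cE(z)^{-1}\dd\cE(z)$ equals $\nu$, and
  its positive modes are locally nilpotent.  The positive modes of
  $\cH$ are also locally nilpotent.  Indeed, together with the
  $\cE_{[j]}$ for $j<\nu$, they span a Lie algebra $\mathfrak a$ such
  that $U(\mathfrak a)m$ is finite-dimensional for $m\in M$.  The
  space $\oC[e^{\pm1}]U(\mathfrak a)m$ is $\mathfrak a$-stable and
  involves only finitely many eigenvalues of $d_\nu$, while
  $\mathfrak a$ lowers $d_\nu$.  The Heisenberg subalgebra of $\Pi$
  therefore acts completely reducibly.  Hence $M_\loc$ is a sum of the
  $\Pi_\nu(\mu)$ tensored with weak $W$-modules~\cite{BDT}.  These
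  $W$-modules are semisimple because $W$ is regular~\cite{ABD}.
\end{proof}

\subsection{Simple modules}\label{sec:simple}
We write $\catU=\bigoplus_{\mu\in\oC/\oZ}\catU_\mu$ for the
decomposition by charge, and similarly for other categories.

\begin{lemma}\label{lem:length}
  Standard modules and finitely generated weight modules have finite
  length, and their filtrations by order are finite.  Taking the socle
  is a bijection from standard modules to simple weight modules.
\end{lemma}
\begin{proof}
  A simple weight module is pure by~\bref{lem:bound}.  It therefore
  embeds in a standard module by~\bref{lem:loc}.  Let $M$ be a nonzero
  submodule of a standard module $S$ of order $\nu$.  Then $M_\loc$ is
  an $A$-submodule of $S$, and hence
  \begin{equation}\label{quotient}
    M_\loc=S,\qquad S/M=(S/M)^{\geq\nu+1}.
  \end{equation}
  Thus $M$ determines $S$, and any two nonzero submodules of $S$
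  intersect nontrivially.

  Now let $M$ be standard or finitely generated.
  By~\bref{sec:gradings}, there are $\nu_0$ and $B$ such that
  $M=M^{\geq\nu_0}$ and all the $\cF_{(j)}$ with $j\geq B$ are locally
  nilpotent.  These modes commute, and so every nonzero subquotient
  contains a nonzero vector annihilated by them.  By~\bref{lem:bound},
  $M^{\geq B+1}=0$, and the simple subquotients have orders between
  $\nu_0$ and $B$.  Their charges lie in finitely many cosets of $\oZ$.
  There are hence only finitely many isomorphism classes of simple
  subquotients.  We choose one weight of $(\cH_0,L_0)$ occurring in
  each class.  The length of any chain of submodules is at most the
  total dimension of the chosen weight spaces of~$M$.
\end{proof}

\begin{lemma}\label{lem:irr}
  If $\mu\notin\oQ/\oZ$, restriction $\catC_\mu\to\catU_\mu$ is an
  equivalence.  The filtration by order splits naturally on
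  $\catU_\mu$.
\end{lemma}
\begin{proof}
  By~\eqref{spectrum}, the $L_0$-eigenvalues on a simple module of
  order $\nu$ lie in $(\nu+1)\mu+\oQ$.  These sets are disjoint for
  different $\nu$.  Decomposing a module by the eigenvalues of $L_0$
  modulo $\oQ$ therefore gives a direct sum of pure modules.  All
  composition factors of a standard module have the same order, and so
  it is simple by~\eqref{quotient}.  By~\bref{lem:loc}, every pure
  module is then a direct sum of standard ones.
\end{proof}

\subsection{The fusion product}\label{sec:fusion}
Weight modules need not be bounded below.  We get around this by a
Kazama--Suzuki transformation, following the idea used for $\hSL2$
in~\cite{FST,Cr2}.  An even lattice lets us avoid superalgebras.  Let
$V_\Gamma=\bigoplus_{m\in\oZ}\pi_{m\gamma}$ be the lattice algebra with
$(\gamma,\gamma)=2$, where $\pi_{m\gamma}$ are Fock modules of the
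current $\gamma$.  With $V_m$ the subspace of charge $m$, we set
\begin{equation*}
  \tV=\bigoplus_{m\in\oZ}V_m\otimes\pi_{m\gamma}\subset V\otimes V_\Gamma.
\end{equation*}
This is a vertex operator algebra whose dimension-zero subspace
is~$\oC$.

\begin{lemma}\label{lem:C2}
  The quotient of the ring $\tV/C_2(\tV)$ by the ideal $(\cH,\gamma)$
  is finite-dimensional.
\end{lemma}
\begin{proof}
  The elements $G^+=\cE\otimes e^\gamma$ and
  $G^-=\cF\otimes e^{-\gamma}$ have zero squares.  It therefore
  suffices to treat the quotient $R$ by $(\cH,\gamma,G^+,G^-)$.  It is
  spanned by the vectors $a\otimes e^{m\gamma}$ with $a\in V_m$.  For
  $a\in V_{m-1}$, the following equality holds in~$R$:
  \begin{equation}\label{Gplus}
    G^+(z)\bigl(a\otimes e^{(m-1)\gamma}\bigr)
    =\pm z^{2m-2}\,\cE(z)a\otimes e^{m\gamma}.
  \end{equation}
  The coefficients of nonnegative powers of $z$ on the left vanish in
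  $R$.  For $m>0$, the vectors $\cE_{[j]}a$ with $j\geq0$ span $V_m$,
  and so $V_m$ does not contribute to $R$.  The same argument with
  $G^-$ applies to $m<0$.  Thus $R$ is a quotient of $V_0/C_2(V_0)$.

  Let $U_{ij}=\cE_{[i]}\cF_{[j]}1$.  By~\eqref{Gplus} with $m=0$, we
  have $U_{ij}=0$ in $R$ for $i\geq2$.  Total derivatives also vanish.
  Hence $U_{ij}=0$ for $i+j\geq2$, and $U_{01}=-U_{10}$.

  Let $F^r\subset V$ be spanned by the monomials in the strong
  generators that contain at least $r$ derivatives.  This filtration
  is finite in each dimension, $F^1=C_2(V)$, and the associated graded
  algebra is commutative~\cite{Li2}.  Pairing each $\cE$ with an $\cF$
  and using descending induction on $r$, we see that $F^r\cap V_0$ is
  spanned by products of the $U_{ij}$ and of derivatives of neutral
  generators, with at least $r$ derivatives in all.  Therefore $R$ is
  generated by $U_{00}$, $U_{10}$, and the neutral generators, and
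  $F^r\cap V_0$ maps into the ideal~$(U_{10}^r)$.

  Because $U_{10}U_{01}-U_{00}U_{11}\in F^3$, we obtain
  $U_{10}^2\in(U_{10}^3)$ in $R$.  Comparing dimensions gives
  $U_{10}^2=0$.  By~\bref{lem:basic}(d), each of the other generators
  has a power in $(U_{10})$.  Thus $R$ is generated by finitely many
  nilpotent elements.
\end{proof}

\begin{lemma}\label{lem:C1}
  A finitely generated grading-restricted generalized $\tV$-module
  $\tM$ is $C_1$-cofinite.
\end{lemma}
\begin{proof}
  By~\bref{lem:C2}, $\tV$ has finitely many strong generators $a^i$,
  among them $\cH$ and $\gamma$.  We choose a finite-dimensional
  generating subspace of $\tM$ that is stable under $\cH_{(j)}$ and
  $\gamma_{(j)}$ for $j\geq0$.  We filter $\tM$ by the total dimension
  of the generators whose modes are applied to this subspace.  On the
  associated graded space, all modes commute.

  Let $Q$ be the quotient of this graded space by the images of all
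  $a^i_{(j)}$ with $j<0$.  Then $\dim\tM/C_1(\tM)\leq\dim Q$.  Only
  finitely many modes act nontrivially on $Q$, and $Q$ is finitely
  generated over them.  Moreover, $\cH(z)=\gamma(z)=0$ on $Q$.
  By~\bref{lem:C2}, a power of $a^i$ is a sum of monomials each of
  which contains $\cH$, or $\gamma$, or a derivative.  Monomials with
  a derivative have a lower filtration degree.  Hence the Laurent
  polynomial $a^i(z)$ is nilpotent on $Q$, and so are its coefficients.
  Therefore $\dim Q<\infty$.
\end{proof}

We use three general results.
\begin{itemize}
\item[(H)] The $C_1$-cofinite grading-restricted generalized modules of
  a vertex operator algebra form a vertex tensor category~\cite{Hu2}.
\item[(I)] Let $\mathscr D$ be a vertex tensor category of finitely
  generated grading-restricted modules that is closed under submodules
  and quotients.  Suppose that the image of an intertwining operator
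  from two objects of $\mathscr D$ to a union of objects of
  $\mathscr D$ lies in $\mathscr D$.  Then these unions form a vertex
  tensor category $\operatorname{Ind}\mathscr D$~\cite{CMY1}.
\item[(E)] A conformal extension lying in a vertex tensor category is a
  commutative algebra in it.  Local modules over this algebra are the
  modules of the extension, with their own fusion product and
  braiding~\cite{HKL,CKM,CMY1}.
\end{itemize}

\begin{lemma}\label{lem:VTC}
  The category $\catU$ is a vertex tensor category.  In particular, it
  is braided and $\boxtimes$ is right exact.
\end{lemma}
\begin{proof}
  Let $\mathscr D$ consist of the $C_1$-cofinite grading-restricted
  generalized $\tV$-modules on which $\cH_0$ and $\gamma_0$ are
  semisimple and $\gamma_0$ has even eigenvalues.  These conditions are
  preserved by fusion.  Hence $\mathscr D$ is a vertex tensor category
  by~(H).

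  An object of $\mathscr D$ has the form
  $\tM=\bigoplus_mM[m]\otimes\pi_{m\gamma}$.  For $a\in V_j$, the field
  of $a\otimes e^{j\gamma}$ factors as $a(z)\otimes e^{j\gamma}(z)$, and
  the fields $a(z)$ make $M=\bigoplus_mM[m]$ a $\oZ$-graded $V$-module.
  This is the usual removal of a Heisenberg factor~\cite{DL}, and it
  matches submodules of $\tM$ with graded submodules of $M$.  Because
  $\tM$ is finitely generated and grading-restricted, $M$ lies in
  $\catU$.  Conversely, take $M\in\catU$ and grade each of its
  components in $\catU_\mu$ by charge minus a constant.  By
  \eqref{spectrum} and~\bref{lem:length}, the dimensions in $M[m]$ are
  bounded below linearly in $|m|$, while $\pi_{m\gamma}$ starts at
  $m^2$.  Thus $\tM$ is grading-restricted and has finite length.  It
  lies in $\mathscr D$ by~\bref{lem:C1}.

  It follows that $\mathscr D$ is closed under submodules and
  quotients.  Images of intertwining operators from two $C_1$-cofinite
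  modules are $C_1$-cofinite~\cite{Miy,CMY1}.  Hence (I) applies.  By
  (E), the $V\otimes V_\Gamma$-modules in
  $\operatorname{Ind}\mathscr D$ form a vertex tensor category.  Each
  of them has the form $M\otimes V_\Gamma$.  Intertwining operators
  among them are those among the modules $M$, tensored with the vertex
  operator of $V_\Gamma$.  Finally, let $M_3\otimes V_\Gamma$ be the
  product of $M_1\otimes V_\Gamma$ and $M_2\otimes V_\Gamma$ with
  $M_i\in\catU_{\mu_i}$.  Then $\tM_3$ is a quotient of
  $\tM_1\boxtimes\tM_2$, and so $M_3\in\catU$.
\end{proof}

\section{$\WW{n}$ modules from $\qSSL{n}{1}$}\label{sec:qg}
We first prove Theorem~\bref{thm:KL} with an unspecified Hopf algebra
$\fN$ in place of $\fB$.  We then use the resulting rigidity to
compute~$\fN$.

\subsection{Nonlocal $A$-modules}\label{sec:nonlocal}
By~(E), applied to $A$ as in~\cite{CMY3}, $A$ is a commutative algebra
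in $\catU$ whose category of local modules is $\catC$.  Let $\catU_A$
be the category of all its modules in $\catU$.  It is abelian and has a
right exact tensor product extending that of $\catC$, which we also
denote by~$\odot$.  The induction functor
\begin{equation*}
  \Phi:\catU\to\catU_A,\qquad\Phi M=A\boxtimes M,
\end{equation*}
is monoidal and is left adjoint to restriction.

\begin{lemma}\label{lem:filtration}
  For $P\in\catU_A$, each $P^{\geq\nu}$ is an $A$-submodule, and
  $P^{\geq\nu}/P^{\geq\nu+1}$ is a direct sum of standard $A$-modules
  of order~$\nu$.
\end{lemma}
\begin{proof}
  The action of $A$ is an intertwining operator $\cY$ of type
  $\binom{P}{A\,P}$ that extends the action of $V$.  Because
  $A=A^{\geq0}$, the first statement follows from~\bref{lem:add}.  We
  may now assume that $P$ is pure of order $\nu$.  By~\bref{lem:loc},
  $P\subset P_\loc$, and $P_\loc$ has a local $A$-action.  The
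  difference between this action and $\cY$ vanishes on $V\otimes P$.
  It is therefore an intertwining operator of type
  $\binom{P_\loc}{A/V\;P}$.  But $A/V=(A/V)^{\geq1}$
  by~\bref{lem:basic}(b), and $(P_\loc)^{\geq\nu+1}=0$.  The difference
  is zero by~\bref{lem:add}.  Hence $P$ is an $A$-submodule
  of~$P_\loc$.
\end{proof}

In particular, all simple objects of $\catU_A$ lie in $\catC$ and have
duals.  The next lemma is close to results in~\cite{CMSY}; we give a
direct proof.

\begin{lemma}\label{lem:exact}
  The product $\odot$ on $\catU_A$ is exact in each argument.
\end{lemma}
\begin{proof}
  A monomorphism is a composition of monomorphisms with simple
  cokernels.  It therefore suffices to consider an exact sequence
  $0\to P_1\xrightarrow{i}P\xrightarrow{\pi}S\to0$ with $S\in\catC$.
  Let $\epsilon:B\to1$ be the pullback of the epimorphism
  $P\odot S^*\to S\odot S^*$ along the coevaluation.  Evaluation gives
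  a map $\sigma:B\odot S\to P$ with $\pi\sigma=\epsilon\odot1$.  Then
  $r=\epsilon\odot1-\sigma(1\odot\pi)$ maps $B\odot P$ to $P_1$, and
  $r(1\odot i)=\epsilon\odot1$.

  Let $\iota:K\to P_1\odot Q$ be the kernel of $i\odot1_Q$.  We have
  \begin{equation*}
    \iota\,(\epsilon\odot1_K)
    =(r\odot1_Q)(1_B\odot i\odot1_Q)(1_B\odot\iota)=0.
  \end{equation*}
  Because $\epsilon\odot1_K$ is an epimorphism, $K=0$.  The other
  argument of $\odot$ is treated symmetrically.
\end{proof}

We set $\gr P=\bigoplus_\nu P^{\geq\nu}/P^{\geq\nu+1}\in\catC$.  We
also use the invertible objects $N_\mu=W\otimes\Pi_0(\mu)$.

\begin{lemma}\label{lem:Hopf}
  There is a Hopf algebra $\fN=\bigoplus_{j\geq0}\fN_j$ in $\catC$, of
  charge zero, with $\fN_j$ of order $j$ and $\fN_0=1$, such that
  $\gr$ is a monoidal equivalence of $\catU_A$ with the category of
  $\fN$-modules in $\catC$.  If $S\in\catC_\mu$ and
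  $\mu\notin\oQ/\oZ$, then $\Phi S$ corresponds to the free module
  $\fN\odot S$.
\end{lemma}
\begin{proof}
  By~\bref{lem:filtration}, $P^{\geq\nu}$ is the unique subobject whose
  composition factors in $\catU_A$ have orders at least $\nu$ while
  those of the quotient have smaller orders.  Hence $\gr$ is exact and
  faithful.  Orders add under $\odot$, and so~\bref{lem:exact} gives
  \begin{equation*}
    (P\odot Q)^{\geq\nu}=\sum_{i+j=\nu}P^{\geq i}\odot Q^{\geq j}.
  \end{equation*}
  Thus $\gr$ is monoidal.  It is the identity on $\catC$.  For
  $S\in\catC$, the braiding of $\catU$ induces an isomorphism
  $P\odot S\to S\odot P$.  By naturality in $P$, $\gr$ takes it to the
  braiding of~$\catC$.

  Let $S\in\catC_\mu$ with $\mu\notin\oQ/\oZ$.  By~\bref{lem:irr},
  \begin{equation}\label{represent}
    \Hom_A(\Phi S,P)=\Hom_V(S,P)=\Hom_\catC(S,\gr P).
  \end{equation}
  We fix one such $\mu$ and set $P_0=\Phi N_\mu\odot N_{-\mu}$.  For
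  an arbitrary $S\in\catC$, it follows that
  \begin{equation*}
    \Hom_A(P_0\odot S,P)=\Hom_A(\Phi N_\mu,P\odot S^*\odot N_\mu)
    =\Hom_\catC(S,\gr P).
  \end{equation*}
  So $\gr$ has the left adjoint $S\mapsto P_0\odot S$.  By Beck's
  theorem, $\catU_A$ is the category of modules over the algebra
  $\fN=\gr P_0$.  By braided reconstruction~\cite{Maj1}, the monoidal
  structure of $\gr$ and its compatibility with the braiding make
  $\fN$ a bialgebra and the equivalence monoidal.  The coproduct is
  given by the action of $\fN$ on the unit of $\fN\odot\fN$.

  By~\bref{lem:add}, $\fN$ has no components of negative order.  Hence
  $\fN_0$ is a quotient of $P_0$.  For $S\in\catC$, we have
  $\Hom_A(P_0,S)=\Hom_\catC(1,S)$, which gives $\fN_0=1$.  A connected
  graded bialgebra has an invertible antipode.  The last statement
  follows from~\eqref{represent}.
\end{proof}

\subsection{Generic charges}\label{sec:generic}
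Let $m$ and $\Delta$ be the product and coproduct of $\fN$.  The
category $\catZ=\YD(\fN)$ consists of the objects $Z\in\catC$ with a
left action $\varrho$ and a left coaction $\delta$ such that
\begin{equation}\label{YD}
  (m\odot\varrho)(1\odot c\odot1)(\Delta\odot\delta)
  =(m\odot1)(1\odot c)(\delta\varrho\odot1)(1\odot c)(\Delta\odot1).
\end{equation}
It is a rigid braided abelian category.  It is the full subcategory in
the Drinfeld center of $\fN$-modules whose half-braidings with the
trivial modules $S\in\catC$ coincide with $c$~\cite{Bes,Lau}.  The
braiding of $\catU$ gives each $\Phi M$ a half-braiding with this
property (see~\cite{Sch,CLR}).  Thus $\Phi$ lifts to a right exact
braided tensor functor
\begin{equation*}
  \Phi:\catU\to\catZ
\end{equation*}
that preserves charges.

\begin{lemma}\label{lem:generic}
  For all but countably many $\mu$, the functor
  $\Phi:\catU_\mu\to\catZ_\mu$ is an equivalence of semisimple
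  categories.
\end{lemma}
\begin{proof}
  Let $S$ be standard of charge $\mu\notin\oQ/\oZ$.  Then
  $\Phi S=\fN\odot S$ as a module.  Its component $S$ has the lowest
  order and is therefore coinvariant.  For any coinvariant subobject
  $S$ of $Z\in\catZ$, Eq.~\eqref{YD} expresses $\delta\varrho$ on
  $\fN_j\odot S$ through its values in lower degrees.  It follows that
  the $\fN$-linear map $\fN\odot S\to Z$ respects the coaction.  Hence
  \begin{equation}\label{Verma}
    \Hom_\catZ(\Phi S,Z)=\Hom_\catC(S,Z^{\mathrm{co}}),
  \end{equation}
  where $Z^{\mathrm{co}}$ denotes the coinvariants.

  The projection $\Phi S\to S$ induces a comodule map $\Sh$ from
  $\Phi S$ to the cofree comodule $\fN\odot S$.  This is the Shapovalov
  map.  By~\eqref{YD}, its components
  $\Sh_j\in\End(\fN_j\odot S)$ satisfy
  \begin{equation*}
    \Sh_j=1-\sum_{r=1}^j(m\odot1)(1\odot c)(\Sh_{j-r}\odot1)
    (1\odot c)(\Delta_{j-r,r}\odot1).
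  \end{equation*}
  We write $S=S_0\odot N_\mu$ with $S_0$ of charge zero, and identify
  $\End(\fN\odot S)$ with $\End(\fN\odot S_0)$.  In the $r$th term,
  $\fN_r$ makes a full turn around $N_\mu$, which contributes the
  factor $e^{2i\pi r\mu}$.  Hence $\Sh$ is a polynomial in
  $e^{2i\pi\mu}$ with the constant term~$1$.  There are only countably
  many $S_0$.  Outside a countable set of charges, $\Sh$ is therefore
  invertible for every $S$.

  For such $\mu$, each $\Phi S$ is a cofree comodule.  It is generated
  by its coinvariants $S$.  Every nonzero subobject has nonzero
  coinvariants, and so $\Phi S$ is simple.  By~\eqref{Verma}, the
  $\Phi S$ are pairwise nonisomorphic and exhaust the simple objects of
  $\catZ_\mu$.  All objects of $\catZ_\mu$ are then injective
  comodules, and so $Z\mapsto Z^{\mathrm{co}}$ is exact on $\catZ_\mu$.
  By~\eqref{Verma}, the simple objects are projective.  It remains to
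  use~\bref{lem:irr}.
\end{proof}

\subsection{From generic charges to all charges}\label{sec:all}
We call the charges in~\bref{lem:generic}, and objects of these
charges, \textit{generic}.  Any finite number of conditions of the form
``$\mu_0\pm\mu$ is generic'' can be met by a single $\mu$.  We set
$N'_\mu=N_{-\mu}\odot D$.  By~\bref{lem:basic}(c), there is an
epimorphism
\begin{equation}\label{epi}
  \epsilon:N_\mu\boxtimes N'_\mu\to D\to V
\end{equation}
for every $\mu$.  The next proof uses only~\eqref{epi},
Lemma~\bref{lem:generic}, right exactness, and the rigidity of~$\catZ$.

\begin{lemma}\label{lem:all}
  The functor $\Phi:\catU\to\catZ$ is an equivalence, and $\catU$ has
  enough projectives.
\end{lemma}
\begin{proof}
  All objects below have a definite charge.  We first show that $\Phi$
  is faithful.  Let $f:M\to M'$ satisfy $\Phi f=0$.  We choose $\mu$
  such that $M\boxtimes N_\mu$ is generic.  Then
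  $f\boxtimes1_{N_\mu}=0$.  Tensoring with $N'_\mu$ gives
  $f\circ(1_M\boxtimes\epsilon)=0$, and hence $f=0$.

  Next, let $P=M_1\boxtimes M_2$ with $M_1$ and $M_2$ generic.  The
  object $\Phi P$ is projective, being the product of a projective
  object and a rigid one.  We claim that
  \begin{equation}\label{full}
    \Hom_\catU(P,M)\to\Hom_\catZ(\Phi P,\Phi M)
  \end{equation}
  is surjective for every $M$ of the same charge as $P$.  We set
  $M_3=N_\mu$ and $M_4=N'_\mu\boxtimes M$.  We choose $\mu$ such that
  $M_3$, $M_4$, and $(\Phi M_3)^*\odot\Phi M_1$ are generic.  The last
  object is then $\Phi M_5$ for some $M_5$.  By~\eqref{epi},
  $M_3\boxtimes M_4$ maps onto $M$.  Any morphism $\Phi P\to\Phi M$
  therefore lifts to a morphism
  \begin{equation*}
    g:\Phi M_1\odot\Phi M_2\to\Phi M_3\odot\Phi M_4.
  \end{equation*}
  Rigidity of $\Phi M_3$ gives $g=(1\odot\beta)(\alpha\odot1)$, where
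  \begin{align*}
    \alpha&=\mathrm{coev}\odot1:\ \Phi M_1\to\Phi M_3\odot\Phi M_5,\\
    \beta&=(\mathrm{ev}\odot1)(1\odot g):\
    \Phi M_5\odot\Phi M_2\to\Phi M_4.
  \end{align*}
  Both $\alpha$ and $\beta$ are morphisms between generic objects.
  They therefore come from $\catU$, and so does $g$.  Thus~\eqref{full}
  is bijective.

  By~\eqref{epi}, every object of $\catU$ is a quotient of such a $P$,
  and hence is the cokernel of a map between two of them.  Since $\Phi$
  is right exact, it is fully faithful.  Similarly, every $Z\in\catZ$ is
  a quotient of $\Phi N_\mu\odot(\Phi N'_\mu\odot Z)$, which has the
  form $\Phi P$ for a suitable $\mu$.  Hence $Z$ is the cokernel of a
  map $\Phi P'\to\Phi P$ and lies in the image of $\Phi$.  The objects
  $P$ are now projective in~$\catU$.
\end{proof}

Lemmas~\bref{lem:length}, \bref{lem:VTC}, and~\bref{lem:all} prove
Theorem~\bref{thm:rigid}.  They also identify the standard modules.
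Restriction $\catU_A\to\catU$ is right adjoint to induction.  It
therefore corresponds to the right adjoint of the forgetful functor
from $\catZ$ to $\fN$-modules, which is coinduction.  Thus, for every
$S\in\catC$,
\begin{equation}\label{coinduced}
  \Phi S\cong\fN\odot S,\quad\text{with the cofree coaction}.
\end{equation}

\subsection{The exterior algebra}\label{sec:exterior}
It remains to show that $\fN=\fB$.

\begin{lemma}\label{lem:top}
  We have $\fN_n=X_n$ and $\fN_j=0$ for $j>n$.
\end{lemma}
\begin{proof}
  Let $\mu\notin\oQ/\oZ$.  Then~\eqref{epi} is a nonzero pairing of two
  simple objects in a rigid category, and so they are dual to each
  other.  Applying $\Phi$ gives $\fN^*\cong\fN\odot D$ in $\catC$.  The
  component of lowest order on the right is $D=X_n^*$.
\end{proof}

\subsubsection{The case $p'=n$}
Let $j>0$ be minimal with $\fN_j\neq0$, and let $S$ be a simple summand
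of $\fN_j$.  By~\eqref{coinduced}, $\fN_j$ is the lowest component of
$\Phi(A/V)$, and hence a quotient of it in $\catU_A$.  There is
therefore a nonzero $V$-linear map $A\to S$.  It follows that $S$ has
integer dimensions.

We have $S=E(\lambda,0)\otimes\Pi_j(0)$,
$\Delta(\lambda,0)\in\frac1{2p}\oZ$, and $\ell=\frac{(n-1)p}{n^2}-1$.
Because $(n-1)p$ is prime to $n$, Eq.~\eqref{spectrum} shows that $n^2$
divides $j(j+n)$.  After dividing $j$ and $n$ by their greatest common
divisor, we see that $n$ divides $j$.  Thus $\fN=1\oplus X_n$, and this
is the Nichols algebra of~$X_n$.

\subsubsection{The case $p'>n$}\label{sec:screening}
The $W^k\otimes\Pi$-module generated by $e^\psi$ has the simple
quotient $X=X_1$.  By skew-symmetry, the screening is given by
\begin{equation*}
  \Psi(a)=\operatorname{Res}_z e^{zL_{-1}}a(-z)e^\psi.
\end{equation*}
It therefore defines a derivation $\Psi:A\to X$.  This map vanishes on
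$V$ and is thus $V$-linear.  It is nonzero because $\Psi(e^{-\Xi})$ is
a nonzero exponential.  By adjunction and~\eqref{coinduced}, $X$ is a
summand of~$\fN_1$.

We need some facts about the $W$-modules $E(0,\lambda')$, which follow
from the modular $S$-matrix and the Verlinde
formula~\cite{FKW,AvE,Cr1}.  They have the $\hSL{n}$ fusion rules at
level $p'-n$.  Their categorical dimensions are
$e^{2i\pi(\lambda',\rho)}\dim_q\lambda'$.  Two different weights
$\lambda'$ in one class modulo the root lattice give nonisomorphic
modules.  Indeed, for $p>n$, the weight $\lambda=0$ has a trivial
stabilizer in $\oZ_n$.  For $p=n$, the generator of $\oZ_n$ shifts the
class of $\lambda'$ by $p'$, which is prime to~$n$.

We note that $q^2$ is a primitive root of unity of order $p'$, and we
write $[j]=(q^j-q^{-j})/(q-q^{-1})$.

\begin{lemma}\label{lem:Nichols}
  For $p'>n$ and $j\leq n$, the degree-$j$ component of the Nichols
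  algebra of $X$ is~$X_j$.
\end{lemma}
\begin{proof}
  Let $E=E(0,\omega_1)$.  Its square is
  $E(0,2\omega_1)\oplus E(0,\omega_2)$, where the first summand is
  absent if $p'=n+1$.  The twists are given by~\eqref{Delta}.  They
  show that the braiding acts on these summands by
  $\epsilon_1q^{1-1/n}$ and $\epsilon_2q^{-1-1/n}$ with
  $\epsilon_i=\pm1$.  In a ribbon category, the trace of $c_{E,E}$ is
  the twist of $E$ times its dimension.  This gives
  \begin{equation*}
    \epsilon_1q\,[n+1]+\epsilon_2q^{-1}[n-1]=q^n[2].
  \end{equation*}
  One solution is $\epsilon_1=1$, $\epsilon_2=-1$.  It is the only one,
  because $[2]\neq0$, $[n-1]\neq0$, and $[n+1]$ vanishes only when the
  first summand is absent.  The self-braiding of $\Pi_1(0)$ is
  $e^{-i\pi\ell}=-q^{-1+1/n}$.  Hence, on $X\odot X$,
  \begin{equation}\label{Hecke}
    (c+1)(c-q^{-2})=0,
  \end{equation}
  and the $q^{-2}$-eigenspace is~$X_2$.

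  Let $J_j\subset X^{\odot j}$ be the joint $q^{-2}$-eigenspace of the
  elementary braidings.  By~\eqref{Hecke}, the quantum symmetrizer maps
  $X^{\odot j}$ to $J_j$.  It acts on $J_j$ by a nonzero multiple of
  $[j]!\neq0$.  The degree-$j$ component of the Nichols algebra is
  therefore~$J_j$.

  By the Pieri rule, $X_j$ occurs in $X^{\odot j}$ exactly once.  All
  elementary braidings, being conjugate, act on it by the same scalar.
  This scalar is $q^{-2}$ because
  $X_j\subset X_2\odot X^{\odot(j-2)}$.  Thus $X_j\subset J_j$.  By
  induction, $J_j\subset X_{j-1}\odot X$.  The only other possible
  summand of this product corresponds to the hook $(2,1^{j-2})$.  Its
  twist differs from that of $X_j$ by the factor $q^{2j}\neq1$.  The
  twist is a scalar on $J_j$, and so $J_j=X_j$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\bref{thm:KL}]
  Let $p'>n$.  The summand $X\subset\fN_1$ is primitive.  It generates
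  a graded Hopf subalgebra $\fN'\subset\fN$, which maps onto the
  Nichols algebra $\fB$ of $X$.  By~\bref{lem:top}
  and~\bref{lem:Nichols}, all three algebras have the top
  component~$X_n$.

  The left integrals of a Hopf algebra in $\catC$ form an invertible
  object~\cite{Tak}.  In the connected graded case, the top component
  of any nonzero graded ideal consists of integrals.  Every such ideal
  therefore contains the top component of the algebra.  The kernels of
  the surjections $\fN'\to\fB$ and $\fN^*\to(\fN')^*$ do not contain
  it, and so they vanish.  Hence $\fN=\fB$.  The theorem now follows
  from~\bref{lem:all} and~\eqref{coinduced}.
\end{proof}

\begin{proof}[Proof of Corollary~\bref{cor}]
  As a $V$-module, $S\boxtimes S'$ is $\Phi S\odot S'$.
  By~\eqref{coinduced}, its filtration by order has the quotients
  $X_j\odot S\odot S'$.  If the total charge is not rational, the
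  filtration splits by~\bref{lem:irr}.  This proves~(i).

  The morphism $\Phi\Psi:\fB\to\fB\odot X$ is a nonzero map into a
  cofree comodule.  It is therefore proportional to
  $(1\odot\mathrm{pr}_1)\Delta$, where $\mathrm{pr}_1$ is the
  projection on $X$.  In a Nichols algebra, this map is injective in
  all positive degrees.  Hence its kernel is $1=\Phi V$, which
  proves~(ii).
\end{proof}

\section{Conclusions}
At the levels~\eqref{level}, questions about weight modules of
$\WW{n}$ reduce to the $W_n$ minimal model and an exterior algebra with
at most $n+1$ simple summands.  The number $n$ enters only through the
dimension of $\cE$, which fixes the order of $D$ and with it the top
degree of the Hopf algebra.

The arguments in~\bref{sec:order}--\bref{sec:all} use little about
$\WW{n}$.  They need the rationality and $C_2$-cofiniteness of $W$, the
charges of the strong generators, the gradings in~\bref{sec:gradings},
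and Lemma~\bref{lem:basic}.  They should apply to other algebras
obtained from rational ones by inverse Hamiltonian reduction.  The
subregular W~algebras of $so(2n+1)$ are the first candidates, with
quantum $osp(2|2n)$ as the expected answer.

We have not treated irrational $k$, where the untruncated
$\qSSL{n}{1}$ should appear.  The filtration by order is still
available there, but Lemma~\bref{lem:basic}(d) fails and $W$ is not
rational.  The fusion product would have to be constructed in another
way.

\appendix

\section{The lower cases}

\subsection{The $\hSL2$ algebra}
For $n=2$, $W$ is a Virasoro minimal model and $E(0,\omega_1)$ is its
module degenerate at level two.  For $p'>2$, the algebra $\fB$ has
three components.  Corollary~\bref{cor} gives the three groups of
terms, with consecutive spectral flows, in the fusion rules
of~\cite{CR}.

\subsection{The Bershadsky--Polyakov algebra}
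Let $n=3$, $p'>3$, $S=E\otimes\Pi_\nu(\mu)$, and
$S'=E'\otimes\Pi_{\nu'}(\mu')$.  We write $\times$ for the $W_3$ fusion
product and set $G=E\times E'$ and
$\Pi^j=\Pi_{\nu+\nu'+j}(\mu+\mu')$.  If $\mu+\mu'$ is not rational,
then
\begin{multline*}
  S\boxtimes S'=(G\otimes\Pi^0)
  \oplus\bigl((E(0,\omega_1)\times G)\otimes\Pi^1\bigr)\\
  \oplus\bigl((E(0,\omega_2)\times G)\otimes\Pi^2\bigr)
  \oplus(G\otimes\Pi^3).
\end{multline*}

\subsection{The smallest denominators}
For $p=n$ and $p'=n+1$, we have $W=\oC$.  The object $X$ is invertible,
with the self-braiding $q^{-2}=e^{2i\pi/(n+1)}$.  Hence
$\fB=\oC[x]/(x^{n+1})$.  This is the nilpotent part of the unrolled
small quantum $\SL2$, in agreement with the singlet
case~\cite{CMY2,CLR}.

For $p'=n$, the self-braiding of $X_n$ is $e^{-i\pi n^2\ell}$.  The
integer $n^2\ell=(n-1)p-n^2$ is always odd.  Thus $X_n$ is a fermion,
as the equality $\fB=1\oplus X_n$ requires.

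\end{document}
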